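\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ss}{\mathcal{S}}

\begin{document}
\title{Cuspidal representations of reductive $p$-adic groups\\ are compactly induced}
\author{Claude}
\date{Autonomous unpublished manuscript}
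\maketitle

\begin{abstract}
\noindent Let $G$ be a connected reductive group over a non-archimedean local field of residual characteristic $p$. We prove that every irreducible cuspidal representation of $G$, over any field of characteristic different from $p$, is compactly induced from the stabiliser of a point of the reduced building. There is no hypothesis on $G$ or on $p$, and the result is new for complex representations. The inducing datum is canonical up to conjugacy. More generally, we decompose the category of all cuspidal representations over any commutative ring in which $p$ is invertible.
\end{abstract}

\section{Introduction}

The study of congruences between automorphic forms calls for representations of a reductive $p$-adic group $G$ with coefficients other than the complex numbers. As long as $p$ is invertible in the coefficients, much of the complex theory survives \cite{Vig}. In particular, the basic objects are still the \emph{cuspidal} representations, those whose proper Jacquet modules all vanish. A long-standing conjecture predicts that each irreducible one is compactly induced from an open subgroup which is compact modulo the centre.

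For complex representations, this is known for general linear groups \cite{BK}, for classical groups with $p$ odd \cite{St}, and for tamely ramified groups when $p$ does not divide the order of the Weyl group \cite{Yu,Kim,F1}. Kurinczuk and Stevens \cite{KS} proved it for classical groups with $p$ odd over every algebraically closed field of characteristic different from $p$. Their partial uniqueness theorem was completed in \cite{KSS}. The modular case is also known for general linear groups and their inner forms \cite{Vig,MiSe}, for quaternionic classical groups with $p$ odd \cite{Sk}, and for the tame groups above \cite{F2}. Henniart and Vign\'eras \cite{HV} descended such results to arbitrary fields. All of these works depend on explicit constructions. The constructions available for every $p$, such as \cite{LNY}, are not known to be exhaustive. By a geometric method, Weissman \cite{W} proved the conjecture in relative rank one; see also \cite{JW}.

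We prove the conjecture in general. Let $G$ be the group of points of any connected reductive group over a non-archimedean local field of residual characteristic $p$. Let $R$ be a commutative ring in which $p$ is invertible. For a point $x$ of the building, let $K_x$ be the stabiliser of its image $\bar x$ in the reduced building; this group is open and compact modulo the centre. We single out a class of irreducible representations of the Moy--Prasad group $G_{x,0+}$, which we call \emph{polystable}. A \emph{cuspidal type} is a pair $(\bar x,\sigma)$, where $\sigma$ is an irreducible smooth $R$-representation of $K_x$ such that
\begin{itemize}
\item only polystable representations occur in its restriction to $G_{x,0+}$;
\item $\sigma^{U\cap K_x}=0$ for the unipotent radical $U$ of every proper parabolic subgroup.
\end{itemize}

\begin{theoremA}[Theorem \ref{main}]
Compact induction from $K_x$ takes every cuspidal type $(\bar x,\sigma)$ to an irreducible cuspidal $R$-representation of $G$. Every irreducible cuspidal $R$-representation of $G$ is obtained in this way.
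\end{theoremA}

The cuspidal type can be recovered from the representation, and irreducibility is not needed for this. For a smooth representation $V$, let $V_x$ be the part on which $G_{x,0+}$ acts through polystable representations.

\begin{theoremB}[Theorems \ref{decomp} \& \ref{main}]
Every cuspidal $R$-representation $V$ is the direct sum of the subspaces $V_x$, taken over the points $\bar x$ of the reduced building. Two cuspidal types induce isomorphic representations if and only if they are conjugate in $G$.
\end{theoremB}

Our types are characterised by an intrinsic condition rather than listed. Where explicit constructions exist, they therefore carry arithmetic information which we do not recover.

Here is an outline of the method. To an irreducible representation $\eta$ of $G_{x,s}$ we attach the cone of directions at $x$ whose unipotent radicals fix a non-zero vector of $\eta$. We call $\eta$ polystable if every direction in this cone has an opposite in the cone, and the same holds on all deeper filtration subgroups. For a character of $G_{x,s}/G_{x,s+}$, this is modelled on the Hilbert--Mumford criterion for a closed orbit (cf.\ \cite{BHMR}), and it refines the non-degeneracy condition of Moy and Prasad \cite{MP}. The definition involves no Lie algebra and no centraliser, which is why wild ramification causes no difficulty.

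A geodesic line determines a Levi subgroup $L$, and a parahoric induction $\theta\mapsto i(\theta)$ from $L\cap G_{x,s}$ to $G_{x,s}$ at each of its points. Polystability controls intertwining in these terms.

\begin{theoremC}[Theorem \ref{intertwining}]
If polystable representations of $G_{x,s}$ and $G_{y,s}$ intertwine, then they are parahorically induced from the same representation, along a line through $x$ and $y$. Their intertwining space is one-dimensional.
\end{theoremC}

The main work is to show that there are enough polystable representations.

\begin{theoremD}[Theorems \ref{compat} \& \ref{existence}]
The representation $i(\theta)$ is polystable if and only if $\theta$ is. Every non-zero smooth $R$-representation $V$ of $G$ has $V_x\ne0$ for some $x$.
\end{theoremD}

Theorem C makes the set of $x$ with $V_x\neq0$ behave like a convex set. A wall-crossing argument then shows that, for cuspidal $V$, it has dimension zero in the reduced building. Theorems A and B follow.

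Several ingredients come from earlier work. Parahoric induction is due to Dat \cite{Dat} and was developed by Crisp, Meir and Onn \cite{CMO}. Lemma \ref{serre} is a version of a result of Serre \cite{Serre}. The wall-crossing adapts an argument of Howlett and Lehrer \cite{HL}. The identity in Theorem \ref{intertwining} is of the kind axiomatised by Meyer and Solleveld \cite{MeSo}. Refining a type one level at a time is the strategy of \cite{BK,St,F1}.

\section{Notation and background}

We use Bruhat--Tits theory and the Moy--Prasad filtrations as in \cite{BT,MP,KP}, and recall what is needed.

\subsection{The building}

Let $X$ be the enlarged building of $G$, with an invariant CAT(0) metric, and let $\fa_G$ be its space of central translations. Thus $\bar x$ is the image of $x$ in $X/\fa_G$. Rays and lines have constant speed, possibly zero. Each of them lies in an apartment.

A line $x+\RR\lambda$ in an apartment determines opposite parabolic subgroups $P=LU$ and $P^-=LU^-$, where the roots of $U$ are those positive on $\lambda$. Whenever a line is under discussion, these letters refer to it. The group $U$ depends only on the end of the forward ray $c$, and we also denote it by $U_c$. The lines parallel to the given one fill out the enlarged building $X_L$ of $L$, and $\lambda\in\fa_L$.

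Let $G_{x,0}$ be the parahoric subgroup at $x$. It fixes the facet of $x$ pointwise and is transitive on the apartments through $x$. Let $G_{x,s}$ and $G_{x,s+}$ be its Moy--Prasad subgroups. For a subgroup $H$ of $G$ we put $H_{x,s}=H\cap G_{x,s}$. We have $U_{x,0}=U\cap K_x$.

The tangent cone $T_x$ is the space of germs of rays from $x$. It is a CAT(0) union of vector spaces, the germs of apartments, and any two vectors lie in one of these. We identify a small ball about $0\in T_x$ with a ball about $x$, writing $y=x+\mu$. Two vectors are \emph{opposite} if $0$ is their midpoint. Rays with opposite germs form a line. Given a line through $x$ with direction $\lambda$, let $T_x^L\subseteq T_x$ be the tangent cone of $X_L$. The following facts are standard.
\begin{enumerate}
\item[(B1)] The group $G_{x,0+}$ acts trivially on $T_x$. It is transitive on the rays from $x$ with a given germ, and on the lines through $x$ with a given pair of germs.
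\item[(B2)] For $\mu\in T_x$ and $n$ large, the vector $\mu+n\lambda$, formed in an apartment containing $\mu$ and $\lambda$, lies in $T^L_x$. Every apartment containing it contains $\lambda$.
\item[(B3)] If $\lambda$ is tangent to the facet of $x$, then $-\lambda$ is its only opposite, and $T^L_x=T_x$.
\end{enumerate}
For the transitivity in (B1), take $y$ just beyond $x$ on the line. Then $G_{y,0}=U^-_{x,0+}P_{x,0}$, where the first factor fixes the backward ray and the second fixes the forward ray. The same decomposition gives (B2), since $U_{x,0}$ fixes $\mu+n\lambda$.

\subsection{Filtrations and cells}

Let $A$ be the apartment of a maximal split torus with centraliser $Z$. For $s>0$ the groups $G_{x,s}$ are open and pro-$p$. They form a basis of neighbourhoods of $1$, satisfy $gG_{x,s}g^{-1}=G_{gx,s}$, and are left-continuous in $s$. For $x\in A$, the group $G_{x,s}$ is the product, with unique factorisation, of its intersections with the root groups and of a subgroup $Z_s\subseteq Z$ independent of $x$. The former are generated by the affine root groups $U_\psi$ with $\psi(x)\ge s$.

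In particular, a line through $x$ gives an Iwahori decomposition $G_{x,s}=U^-_{x,s}L_{x,s}U_{x,s}$. If $y$ lies ahead of $x$ on the line, there is $\delta>0$, depending only on $x$ and $y$, such that
\begin{equation}\label{far}
L_{y,s}=L_{x,s},\qquad U_{x,s}\subseteq U_{y,s+\delta},\qquad U^-_{y,s}\subseteq U^-_{x,s+\delta}.
\end{equation}
If moreover $y$ is close enough to $x$, for given $s$, then
\begin{equation}\label{near}
\begin{gathered}
G_{x,s+}\subseteq G_{y,s+}\subseteq G_{y,s}\subseteq G_{x,s}\subseteq K_y,\\
U_{y,s+}=U_{y,s}=U_{x,s},\qquad U^-_{y,s+}=U^-_{y,s}=U^-_{x,s+}.
\end{gathered}
\end{equation}
The groups $L_{x,s}$, for $x\in X_L$, have all these properties relative to $L$. Everything below therefore applies to Levi subgroups as well.

Until Section \ref{exhaustion} we work with a bound $\rho>0$ on the depth. Let $\Psi$ consist of the affine roots on $A$, the constant $0$, and the finitely many constants in $(0,\rho]$ at which $Z_t$ jumps. The hyperplanes $\psi=\psi'$, for $\psi,\psi'\in\Psi$, form a locally finite arrangement which is stable under the normaliser of $A$. It defines a $G$-invariant partition of $X$ into \emph{cells}, refining the partition into facets. If $x\in A$ is close enough to a given $z\in A$, then $z$ lies in the closure of the cell of $x$, so $z-x$ is tangent to that cell.

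\subsection{Representations and idempotents}

A \emph{type of level $s$ at $x$} is an irreducible smooth complex representation $\eta$ of $G_{x,s}$, where $s>0$. For $r\ge0$, level $r+$ means any level slightly greater than $r$. We abbreviate $\eta^{H_{x,s}}$ to $\eta^H$. For $t\ge s$ we write $\eta_t$ for a constituent of the restriction to $G_{x,t}$; it is unique up to $G_{x,s}$-conjugacy. Two types \emph{intertwine} if there is a non-zero map between them which is equivariant for the intersection of their groups.

Put $\Lambda=\ZZ[1/p,\mu_{p^\infty}]$. The central idempotent $\e_\eta$ of a type, and the normalised Haar measure $e_H$ of a compact pro-$p$ subgroup $H$, take values in $\Lambda$. Identities between them may thus be checked over $\mathbb{C}$ and applied to any smooth $\Lambda$-representation $V$. We say that $V$ \emph{contains} $\eta$ if $\e_\eta V\ne0$.

Representations of finite $p$-groups are monomial, so the block of $\eta$ is a matrix algebra over the domain $\Lambda$. A non-zero idempotent in such an algebra generates the unit ideal. Hence, if $V$ contains $\eta$, every idempotent on $G_{x,s}$ which is non-zero on $\eta$ is non-zero on $\e_\eta V$. In particular $V$ contains every constituent of the restriction of $\eta$ to an open subgroup.

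\section{Parahoric induction}

Fix a line through $x$ and a level $s$. In this section $e_U$ and $e_{U^-}$ are the idempotents of $U_{x,s}$ and $U^-_{x,s}$. A type $\eta$ \emph{splits} along the line if $\eta^U\ne0$ and $\eta^{U^-}\ne0$. The next lemma goes back to \cite{Dat,CMO}.

\begin{lemma}\label{parahoric}
There is a bijection $\theta\mapsto\eta=i(\theta)$ from the types of $L_{x,s}$ to the split types of $G_{x,s}$, characterised by $\eta^U\simeq\theta\simeq\eta^{U^-}$. We have
\[
e_Ue_{U^-}\e_\theta=e_Ue_{U^-}\e_\eta,\qquad e_{U^-}e_Ue_{U^-}\e_\eta=\frac{\dim\theta}{\dim\eta}\,e_{U^-}\e_\eta,
\]
and the scalar is a power of $p$.
\end{lemma}

\begin{proof}
Since $G_{x,s}=P_{x,s}P^-_{x,s}$, Mackey's formula gives
\[
\Hom_{G_{x,s}}\bigl(\ind_{P_{x,s}}^{G_{x,s}}\theta,\ \ind_{P^-_{x,s}}^{G_{x,s}}\theta'\bigr)\simeq\Hom_{L_{x,s}}(\theta,\theta').
\]
So the two inductions have no common constituent if $\theta\not\simeq\theta'$. If $\theta\simeq\theta'$ they have exactly one, with multiplicity one in each. Frobenius reciprocity gives the bijection, and the first identity follows.

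By Schur's lemma, $e_{U^-}e_U$ acts on $\eta^{U^-}$ by a scalar $\kappa$. Take the trace of $e_Ue_{U^-}\e_\theta$ on the regular representation of a large quotient $G_{x,s}/G_{x,t}$. Unique factorisation shows that it is $(\dim\theta)^2$. The first identity shows that it is $\kappa\dim\theta\dim\eta$.
\end{proof}

At another point $y\in X_L$ we define $i$ using the parallel line, and write $i_y$ when necessary.

\begin{lemma}\label{properties}
Let $\eta=i(\theta)$.
\begin{enumerate}
\item Suppose that $y\in X_L$ and $G_{y,t}\subseteq G_{x,s}$. If $\theta'$ is a constituent of $\theta|L_{y,t}$, then $i_y(\theta')$ is a constituent of $\eta|G_{y,t}$.
\item If $c$ is a ray from $x$ in $X_L$ and $\theta^{U_c\cap L}\ne0$, then $\eta^{U_c}\ne0$.
\item The types $i(\theta)$ and $i(\theta')$ are $G_{x,0+}$-conjugate if and only if $\theta$ and $\theta'$ are $L_{x,0+}$-conjugate.
\end{enumerate}
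\end{lemma}

\begin{proof}
(i) Take a non-zero $\theta'$-isotypic vector $v\in\eta^{U^-}$. Then $e_Uv\neq0$, so $e_{U_{y,t}}v\ne0$. The same holds for one of the $G_{y,t}$-isotypic components of $v$. This component is $U^-_{y,t}$-fixed and $\theta'$-isotypic, so its type is $i_y(\theta')$.

(ii) An apartment of $X_L$ containing $c$ also contains the line. So $H=U_c\cap G_{x,s}$ factors as $(H\cap U)(H\cap L)(H\cap U^-)$, and $e_Ue_He_{U^-}=e_Ue_{H\cap L}e_{U^-}$. The right side is non-zero on $\eta$, because $e_U$ is injective on $\eta^{U^-}$.

(iii) One direction is clear. For the other, suppose ${}^g i(\theta)\simeq i(\theta')$ and write $g=u^-mu$ by the Iwahori decomposition of $G_{x,0+}$. Conjugation by $u$ preserves $P_{x,s}$ and is trivial on $P_{x,s}/U_{x,s}$. Hence the $U$-fixed vectors of ${}^{mu}i(\theta)$ afford ${}^m\theta$. This type is also the conjugate of $i(\theta')$ by $(u^-)^{-1}$, so its $U^-$-fixed vectors afford $\theta'$. By Lemma \ref{parahoric}, ${}^m\theta\simeq\theta'$.
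\end{proof}

\section{Intertwining of polystable types}

\begin{defn}
Let $\eta$ be a type of level $s$ at $x$. Its \emph{cone} $C(\eta)\subseteq T_x$ is the set of germs of the rays $c$ from $x$ with $\eta^{U_c}\ne0$. A cone is \emph{balanced} if each of its vectors has an opposite in the cone. The type $\eta$ is \emph{polystable} if $C(\eta_t)$ is balanced for every $t\ge s$. It is \emph{good} if it is polystable and trivial on $G_{x,s}\cap G_{x,\rho+}$.
\end{defn}

These notions are compatible with conjugation by $G$ and with translation by $\fa_G$. We have $C(\eta)\subseteq C(\eta_t)$. By (B1), conjugating $\eta$ by $G_{x,0+}$ does not change its cone. Again by (B1), given a line through $x$ with direction $\lambda$,
\begin{equation}\label{splitcrit}
\pm\lambda\in C(\eta)\iff\text{some $G_{x,0+}$-conjugate of $\eta$ splits along the line.}
\end{equation}
For a type $\theta$ of $L$ we write $C_L(\theta)\subseteq T^L_x$ for its cone. Whether $\theta$ is good does not change when $x$ is translated by $\fa_L$.

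\begin{lemma}\label{tangent}
If $\eta$ is a good type at $x$ and $\mu$ is tangent to the cell of $x$, then $\pm\mu\in C(\eta)$.
\end{lemma}

\begin{proof}
We prove this for $\eta_t$ by descending induction on the jumps $t$ of the filtration at $x$. For $t>\rho$ the type is trivial. Suppose that $t\le\rho$ and $\pm\mu\in C(\eta_{t+})$, and work in an apartment through $x$. All $\psi\in\Psi$ with $\psi(x)=t$ agree on the cell of $x$, so they have the same slope along $\mu$. Replacing $\mu$ by $-\mu$, we may assume that this slope is at most $0$. Then $U_{x,t}=U_{x,t+}$ for the line $x+\RR\mu$, so $\mu\in C(\eta_t)$. This cone is balanced, so it contains $-\mu$ by (B3).
\end{proof}

\begin{thm}\label{intertwining}
Let $\eta,\eta'$ be polystable types of level $s$ at $x,y$ which intertwine. Then there are a line through $x$ and $y$ and a type $\theta$ of $L_{x,s}$ such that $\eta=i_x(\theta)$ and $\eta'=i_y(\theta)$. The intertwining space is one-dimensional, and for all $z\in[x,y]$ we have
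\[
\e_\eta\e_{\eta'}=\e_\eta\,\e_{i_z(\theta)}\,\e_{\eta'}.
\]
\end{thm}

\begin{proof}
We may assume $x\ne y$. We begin with an observation about a line on which $y$ lies ahead of $x$. Let $\zeta$ and $\zeta'$ be types of $G_{x,t}$ and $G_{y,t'}$, where $t\le t'\le t+\delta$ with $\delta$ as in \eqref{far}. Suppose that $\zeta'^{\,U}\ne0$. Then
\begin{equation}\label{propagate}
\text{every non-zero intertwiner $\zeta'\to\zeta$ restricts to a non-zero map $\zeta'^{\,U}\to\zeta^U$.}
\end{equation}
Indeed, by the Iwahori decomposition $\zeta'$ is spanned by the $P^-_{y,t'}$-translates of $\zeta'^{\,U}$. By \eqref{far}, both $P^-_{y,t'}$ and $U_{x,t}$ lie in $G_{x,t}\cap G_{y,t'}$.

We now prove the following by descending induction on $t\in\{s,s+\delta,s+2\delta,\dots\}$. If constituents $\eta_t$ and $\eta'_t$ intertwine, then $(\eta'_t)^{U_c}\ne0$ for some ray $c$ from $x$ through $y$, and $(\eta_t)^{U_{c^-}}\ne0$ for some ray $c^-$ from $y$ through $x$.

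For large $t$ both types are trivial and the claim is clear. In general, choose a constituent $\eta'_{t+\delta}$ of $\eta'_t$ on which the intertwiner is non-zero. It intertwines with a constituent of $\eta_t$ of level $t+\delta$. By induction it has $U_c$-fixed vectors, for some ray $c$ from $x$ through $y$. By \eqref{propagate}, $(\eta_t)^{U_c}\ne0$. Since $C(\eta_t)$ is balanced, there is a ray from $x$, with germ opposite to that of $c$, whose unipotent radical has non-zero fixed vectors in $\eta_t$. Joining this ray to $[y,x]$ gives $c^-$. The other half of the claim follows by symmetry.

Take $t=s$. The rays $c$ and $c^-$ form a line, with $\eta'^{\,U}\ne0$ and $\eta^{U^-}\ne0$. Applying \eqref{propagate} in both directions, we see that $\eta$ and $\eta'$ split along this line. It also shows that the intertwining space embeds in $\Hom_{L_{x,s}}(\eta'^{\,U},\eta^U)$. This proves the first two assertions.

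Finally, $\e_\eta\e_{\eta'}=\sum_\zeta\e_\eta\e_\zeta\e_{\eta'}$, where $\zeta$ runs over the types of level $s$ at $z$. If a term is non-zero, then $\zeta$ intertwines with both $\eta$ and $\eta'$. By \eqref{propagate}, $\zeta^U$ contains $\theta$ and $\zeta^{U^-}\ne0$, so $\zeta=i_z(\theta)$.
\end{proof}

\section{Compatibility with parahoric induction}

\begin{thm}\label{compat}
For every line, every point on it and every level, $i(\theta)$ is good if and only if $\theta$ is good.
\end{thm}

Since $\rho$ is arbitrary, the same then holds for polystability. By induction on the dimension, we assume the theorem for the proper Levi subgroups of $G$. Let $(H_s)$ be the statement for $G$ at level $s$, for all lines and points. We will let $s$ decrease continuously.

\subsection{Convexity of cones}

In the next two lemmas we assume $(H_t)$ for all $t>s$, and $\eta$ is a type of level $s$ at $x$ such that $\eta_{s+}$ is good.

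\begin{lemma}\label{move}
Let $c$ be a ray from $x$ with $\eta^{U_c}\ne0$, and let $y\in c$ be close to $x$. Then $c$ extends to a line such that $\eta|G_{y,s}$ has a constituent $i_y(\theta)$ with $\theta_{s+}$ good.
\end{lemma}

\begin{proof}
By \eqref{near}, there is a constituent $\eta'$ of $\eta|G_{y,s}$ with non-zero $U_c$-fixed vectors. Choose a constituent $\eta_0$ of $\eta'|G_{x,s+}$ with the same property. It is good, so $c$ extends to a line along which it splits, say $\eta_0=i_x(\theta_0)$. By hypothesis $\theta_0$ is good. As $U^-_{y,s}=U^-_{x,s+}$, we have $\eta'^{\,U^-}\supseteq\eta_0^{U^-}\ne0$. So $\eta'=i_y(\theta)$ for some $\theta$ containing $\theta_0$.
\end{proof}

\begin{lemma}\label{cones}
\begin{enumerate}
\item A small vector $\mu\in T_x$ lies in $C(\eta)$ if and only if the constituents of $\eta|G_{x+\mu,s+}$ are good.
\item The cone $C(\eta)$ is convex.
\item If $\eta=i(\theta)$, then $C_L(\theta)=C(\eta)\cap T^L_x$.
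\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $y=x+\mu$. By \eqref{near}, $G_{x,s}$ normalises $G_{y,s+}$, so if one constituent is good then all are. Suppose $\mu\in C(\eta)$. Lemmas \ref{move} and \ref{properties}(i) give a constituent $i_y(\theta_{s+})$, which is good by hypothesis.

Conversely, let $\eta'$ be a good constituent. It intertwines with a good type of $G_{x,s+}$, namely any constituent of its restriction. By Theorem \ref{intertwining} it splits along a line through $x$ and $y$. Since $U_{y,s+}=U_{x,s}$, we get $\mu\in C(\eta)$.

(ii) Let $y,y'$ correspond to small vectors of $C(\eta)$, and let $z\in[y,y']$. By (i), there are good types $\zeta,\zeta'$ of level $s+$ at $y,y'$ such that $\e_\zeta\e_{\zeta'}$ is non-zero on $\eta$. Theorem \ref{intertwining} gives a line and a type $\vartheta$ with $\zeta=i_y(\vartheta)$, such that $i_z(\vartheta)$ occurs in $\eta$. By hypothesis $\vartheta$ is good, and hence so is $i_z(\vartheta)$. Now apply (i) at $z$.

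(iii) By Lemma \ref{properties}(i) and the hypothesis, $\theta_{s+}$ is good. Let $y=x+\mu$ with $\mu\in T^L_x$ small, and let $\theta'$ be a constituent of $\theta|L_{y,s+}$. Then $i_y(\theta')$ is a constituent of $\eta|G_{y,s+}$, and it is good if and only if $\theta'$ is. Apply (i) to $G$ and to $L$.
\end{proof}

\begin{lemma}[{cf.\ \cite[Proposition 2.5]{Serre}}]\label{serre}
Let a line through $x$ have direction $\lambda$, and let $C\subseteq T_x$ be a convex cone containing $\pm\lambda$. Then $C$ is balanced if and only if $C\cap T^L_x$ is balanced.
\end{lemma}

\begin{proof}
Define $\pr:T_x\to T^L_x$ by $\pr(\mu)=(\mu+n\lambda)-n\lambda$ for large $n$. The subtraction takes place in $T^L_x$, which is possible by (B2). The map $\pr$ is the identity on $T^L_x$. It is isometric on every apartment containing $\lambda$, so it preserves lengths of vectors. It does not increase distances, since $n\mapsto d(\mu+n\lambda,\mu'+n\lambda)$ is convex and bounded. By convexity, $\pr(C)\subseteq C$.

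Suppose that $C\cap T^L_x$ is balanced, and let $\mu\in C$. Choose $\mu'\in C\cap T^L_x$ opposite to $\pr(\mu)$. Then $|\mu'|=|\mu|$ and $d(\mu,\mu')\ge d(\pr(\mu),\mu')=2|\mu|$. So $\mu'$ is opposite to $\mu$.

Suppose that $C$ is balanced, and let $\mu\in C\cap T^L_x$. Put $\nu=\mu+n\lambda$ with $n$ large, and choose $\nu'\in C$ opposite to $\nu$. By (B2), an apartment containing $\nu$ and $\nu'$ contains $\lambda$, so $\pr(\nu')$ is opposite to $\nu$. Then $\pr(\nu')+n\lambda$ lies in $C\cap T^L_x$ and is opposite to $\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{compat}}

For $s>\rho$, a type is good only if it is trivial, and $(H_s)$ is clear. It therefore suffices to prove two statements for $0<s\le\rho$. First, if $(H_t)$ holds for all $t>s$, then $(H_s)$ holds. Second, if $(H_t)$ holds for all $t\ge s$, then it holds for all $t$ slightly less than $s$.

\medskip\noindent\emph{First step.} Let $\eta=i(\theta)$ have level $s$. By Lemma \ref{properties}(i), $\eta_{s+}$ is good if and only if $\theta_{s+}$ is. We may assume that both are. The cone $C(\eta)$ contains the two directions of the line. By Lemmas \ref{cones} and \ref{serre}, it is balanced if and only if $C_L(\theta)$ is. This is $(H_s)$.

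\medskip\noindent\emph{Second step.} There are finitely many pairs $(P,P^-)$ up to conjugacy. For each, every point of $X_L$ is $L$-conjugate into a fixed compact subset of an apartment $A\subseteq X_L$. By compactness it is enough to fix $z\in A$, and to treat points $x\in A$ close to $z$ and levels $t<s$ close to $s$.

The vector $\mu=z-x$ is then tangent to the cell of $x$. Let $M$ be the Levi subgroup of the line $x+\RR\mu$, and write $j$ for parahoric induction along this line. Every $\psi\in\Psi$ with $t\le\psi(x)<s$ has $\psi(z)=s$, and so is not constant along $\mu$. Hence
\[
M_{x,t}=M_{x,s}.
\]

Let $\eta$ be a type of level $t$ at $x$ with $\eta_s$ good. We claim that
\begin{equation}\label{claim}
\eta\text{ is good}\iff\pm\mu\in C(\eta).
\end{equation}
One direction is Lemma \ref{tangent}. For the other, by \eqref{splitcrit} we may assume $\eta=j(\vartheta)$. For $t\le t'\le s$, Lemma \ref{properties}(i) lets us take for $\eta_{t'}$ the type $j(\vartheta)$ of level $t'$. Then
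\[
C(\eta_{t'})\subseteq C(\eta_s)=C_M(\vartheta)\subseteq C(\eta_{t'}).
\]
The equality is Lemma \ref{cones}(iii) together with (B3), and the last inclusion is Lemma \ref{properties}(ii). So all these cones equal the balanced cone $C(\eta_s)$. This proves \eqref{claim}. The same equivalence holds for $L$, with $L\cap M$ in place of $M$.

Now let $\eta=i(\theta)$ have level $t$. By $(H_s)$, we may assume that $\eta_s$ and $\theta_s$ are good. By \eqref{claim}, we must show that $\pm\mu\in C(\eta)$ if and only if $\pm\mu\in C_L(\theta)$. The second condition implies the first, by Lemma \ref{properties}(ii).

Assume the first. By Lemma \ref{tangent}, after conjugating $\theta$ by $L_{x,0+}$ we may assume that $\theta_s$ splits along $x+\RR\mu$. It is then parahorically induced from a type of $(L\cap M)_{x,s}=(L\cap M)_{x,t}$. Let $\theta'$ be the type of $L_{x,t}$ induced from this same type, and put $\eta'=i(\theta')$. Then $\theta'$ contains $\theta_s$, and $\pm\mu$ lie in $C_L(\theta')$, hence also in $C(\eta')$.

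Thus $\eta$ and $\eta'$ are $G_{x,0+}$-conjugate to $j(\vartheta)$ and $j(\vartheta')$, for types $\vartheta,\vartheta'$ of $M_{x,t}=M_{x,s}$. Both $\eta$ and $\eta'$ contain $i(\theta_s)$, so the types $j(\vartheta)$ and $j(\vartheta')$ of level $s$ are $G_{x,0+}$-conjugate. By Lemma \ref{properties}(iii), $\vartheta$ and $\vartheta'$ are $M_{x,0+}$-conjugate. Therefore $\eta$ and $\eta'$ are $G_{x,0+}$-conjugate. By Lemma \ref{properties}(iii) again, $\theta$ and $\theta'$ are $L_{x,0+}$-conjugate. So $\pm\mu\in C_L(\theta)$, as required. \qed

\section{Refinement of types}

\begin{thm}\label{existence}
Let $V$ be a smooth $\Lambda$-representation of $G$ with a non-zero vector fixed by some $G_{x,\rho}$. Then $V$ contains a good type of level $0+$.
\end{thm}

\begin{proof}
Let $s$ be the infimum of the levels of the good types contained in $V$. The hypothesis and left-continuity give $s<\rho$.

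We first show that $V$ contains a good type of level $s+$. Choose good types $\eta^{(n)}$ contained in $V$, at points $x_n$ and of levels $s_n>s$, with $s_n\to s$. After conjugating and passing to a subsequence, the $x_n$ lie in one apartment and converge to a point $z$. For large $n$, the vector $z-x_n$ is tangent to the cell of $x_n$, and $G_{z,s+}\subseteq G_{x_n,s_n}$.

Fix such an $n$. By Lemma \ref{tangent}, after a further conjugation $\eta^{(n)}=i(\theta)$ along the line $x_n+\RR(z-x_n)$. The type $\theta$ is good by Theorem \ref{compat}. We have $L_{z,s+}\subseteq L_{x_n,s_n}=L_{z,s_n}\subseteq L_{z,s+}$, so $\theta$ is a good type of level $s+$ at $z$. The type $i_z(\theta)$ of level $s+$ is good by Theorem \ref{compat}. It is contained in $V$ by Lemma \ref{properties}(i).

It remains to show that $s=0$. Suppose $s>0$. Consider the triples $(x,\eta,c)$ such that
\begin{itemize}
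\item $\eta$ is a type of level $s$ at $x$, contained in $V$, with $\eta_{s+}$ good;
\item $c$ is a ray from $x$ with $\eta^{U_c}\ne0$.
\end{itemize}
Such triples exist by the first part, since $c$ may be constant. Choose one with $\dim U_c$ maximal. Lemma \ref{move} gives a line extending $c$, with direction $\lambda$ say, a point $y$ on it, and a type $\eta'=i_y(\theta)$ of level $s$ contained in $V$. Here $\theta_{s+}$ is good, and hence so is $\eta'_{s+}$.

Suppose that $\theta^{U_{c'}\cap L}\ne0$ for a ray $c'$ from $y$ in $X_L$ whose direction $\nu$ is not in $\fa_L$. Since $\eta'^{\,U}\simeq\theta$, the type $\eta'$ has non-zero vectors fixed by $(U_{c'}\cap L)U$. This is the unipotent radical attached to the direction $\nu+n\lambda$ for large $n$, and it is larger than $U$. That contradicts maximality.

Hence $C_L(\theta)=\fa_L$, which is balanced. So $\theta$ is good, and $\eta'$ is good by Theorem \ref{compat}. By left-continuity, $\eta'$ is also a good type of some level less than $s$. This contradicts the definition of $s$.
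\end{proof}

\section{Crossing walls}

Let $\e_x$ be the sum of the idempotents $\e_\eta$ over the finitely many good types $\eta$ of level $0+$ at $x$. It depends only on $\bar x$, and $g\e_xg^{-1}=\e_{gx}$. At level $0+$ the conjugation in \eqref{splitcrit} is trivial, so $\eta$ splits along a line as soon as $C(\eta)$ contains its two directions.

\begin{thm}\label{orthogonal}
If $V$ is a cuspidal $\Lambda$-representation of $G$ and $\bar x\ne\bar y$, then $\e_x\e_yV=0$.
\end{thm}

\begin{proof}
Put $\Ss=\{x\in X:\e_xV\ne0\}$, which we may assume to be non-empty. By Theorems \ref{intertwining} and \ref{compat},
\begin{equation}\label{segment}
\e_x\e_yV\ne0\implies[x,y]\subseteq\Ss.
\end{equation}
The set $\Ss$ is a union of cells. Indeed, let $x,x'$ lie in one cell, so that $G_{x,0+}=G_{x',0+}$. A good type at $x$ splits along $x+\RR(x'-x)$ by Lemma \ref{tangent}, so it is good at $x'$ by Theorem \ref{compat}.

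Let $d$ be the largest dimension of a cell in $\Ss$. Since $\Ss$ is stable under $\fa_G$, by \eqref{segment} it suffices to prove that $d=\dim\fa_G$.

\medskip\noindent\emph{The flat through a maximal cell.} Take a cell $\Omega\subseteq\Ss$ of dimension $d$, in an apartment $A$. Choose $y\in\Omega$ and a generic vector $\lambda$ tangent to $\Omega$. Let $L,U,U^-$ be attached to the line $y+\RR\lambda$, and put $\Ff=y+\fa_L$, which contains $\Omega$. The affine roots which are not constant on $\Ff$ cut it along \emph{walls} into open \emph{chambers}. An affine root vanishing at $y$ vanishes on $\Omega$, so $y$ lies in a chamber $D_0$.

As $w$ varies in a chamber $D$, the group $G_{w,0+}$ is constant. So are the groups
\[
U_w:=U_{w,0}=U_{w,0+},\qquad U^-_w:=U^-_{w,0}=U^-_{w,0+}.
\]
The vector $\lambda$ is tangent to the facet of $w$. By (B3), a good type of level $0+$ at $w$ with non-zero $U^-$-fixed vectors therefore splits. By Theorem \ref{compat}, these types are exactly the $i_w(\theta)$, where $\theta$ runs over the good types of $L_{y,0+}$. Hence
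\[
W_D:=e_{U^-_w}\e_wV=\bigoplus_\theta e_{U^-_w}\e_{i_w(\theta)}V
\]
does not depend on $w\in D$. By Lemma \ref{parahoric}, $e_{U_w}$ is injective on $W_D$.

By Lemma \ref{tangent} we have $W_{D_0}\ne0$, so $D_0\subseteq\Ss$. Thus $\dim\Ff=d$, and $\Ff$ is the affine span of $\Omega$. We must show that $L=G$. Suppose not.

\medskip\noindent\emph{A non-zero Jacquet module.} The ray with direction $\lambda$ from a generic point of $D_0$ crosses walls one at a time, passing through chambers $D_0,D_1,\dots$. The corresponding groups $U_0\subseteq U_1\subseteq\cdots$ exhaust $U$. Let $D,D'$ be consecutive chambers and $w'\in D'$. We will show that, for $v\in W_D$,
\begin{equation}\label{cross}
\e_{w'}v\in W_{D'},\qquad e_{U_{w'}}v=e_{U_{w'}}\e_{w'}v,\qquad \e_{w'}v=0\implies v=0.
\end{equation}
Granting this, a non-zero $v_0\in W_{D_0}$ gives non-zero vectors $v_k\in W_{D_k}$ with $e_{U_k}v_0=e_{U_k}v_k\ne0$ for all $k$. Then $v_0$ has non-zero image in the Jacquet module $V_U$. This contradicts cuspidality.

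\medskip\noindent\emph{Proof of \eqref{cross}.} The vector $v$ is fixed by $U^-_{w'}$, and $v=\sum_\theta\e_\theta v$ with $\theta$ good. This gives the first assertion, and the second follows from the first identity of Lemma \ref{parahoric} at $w'$. In particular, the first two assertions show that $\e_{w'}v$ is determined by $e_{U_{w'}}v$, so it does not depend on the choice of $w'\in D'$.

For the third, let $H$ be the wall separating $D$ from $D'$, and choose a generic point $z$ of their common face. Take $w\in D$ and $w'\in D'$ close to $z$, on the normal to $H$ at $z$ in $\Ff$, and at equal distances from $z$. Then $U_{w'}=U_{z,0}$. The cell of $w$ is open in $\Ff$, so it has dimension $d$.

Suppose that $v\ne0$ and $\e_{w'}v=0$. Let $u\in U_{w'}\setminus U_w$, and put $w_1=u^{-1}w$, so that $w_1\ne w$. We claim that $\e_{w_1}v=0$.

Assume otherwise. Then $[w,w_1]\subseteq\Ss$ by \eqref{segment}. The cell of $w$ has maximal dimension, so it is open in $\Ss$. Hence the segment begins inside $D$. Choose $g\in G_{w,0}$ with $w_1\in gA$. Since $g$ fixes the closure of $D$ pointwise, $[w,g^{-1}w_1]$ is a segment of $A$ which begins inside $\Ff$. So $g^{-1}w_1\in\Ff$.

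Both $g$ and $u$ fix a neighbourhood of $z$ in $H$. So $g^{-1}w_1$ and $w$ are at the same distance from each point of this neighbourhood. They are distinct points of $\Ff$, so $g^{-1}w_1$ is the mirror image $w'$ of $w$.

Now $G_{w,0}=U^-_wU_wL_{w,0}$, and the last two factors fix $w'$. Hence $w_1=u^-w'$ for some $u^-\in U^-_w$. As $u^-$ fixes $v$, we obtain $\e_{w_1}v=u^-\e_{w'}v=0$. This proves the claim.

Therefore $\e_wuv=u\e_{w_1}v=0$ for all $u\in U_{w'}\setminus U_w$. Since $e_{U_{w'}}v=e_{U_{w'}}\e_{w'}v=0$, it follows that
\[
0=\e_we_{U_{w'}}v=[U_{w'}:U_w]^{-1}e_{U_w}v.
\]
But $e_{U_w}$ is injective on $W_D$. This contradiction proves \eqref{cross}.
\end{proof}

\section{Exhaustion}\label{exhaustion}

We now let $\rho$ vary, and write $\e_x^\rho$ for $\e_x$. The cone of a type depends only on dimensions of spaces of fixed vectors, so the set of good types is stable under $\operatorname{Aut}(\mathbb{C})$. Hence $\e_x^\rho$ takes values in $\Lambda\cap\mathbb{Q}=\ZZ[1/p]$. These idempotents increase with $\rho$.

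Let $R$ be a commutative ring in which $p$ is invertible. For a smooth $R$-representation $V$ of $G$ or of $K_x$, put
\[
V_x=\bigcup_\rho\e_x^\rho V.
\]
This is an exact functor with values in the $R$-representations of $K_x$, and it depends only on $\bar x$.

\begin{thm}\label{decomp}
If $V$ is a cuspidal $R$-representation of $G$, then
\[
V=\bigoplus_{\bar x\in X/\fa_G}V_x\simeq\bigoplus_{\bar x\in G\backslash X/\fa_G}\ind_{K_x}^GV_x .
\]
\end{thm}

\begin{proof}
The ring $\Lambda$ is free over $\ZZ[1/p]$. Applying Theorem \ref{orthogonal} to $V\otimes_{\ZZ[1/p]}\Lambda$ gives $\e^\rho_x\e^\rho_yV=0$ for all $\rho$ and all $\bar x\ne\bar y$. So the sum of the $V_x$ is direct.

This sum is stable under $G$, since $gV_x=V_{gx}$. By exactness, the quotient $Q$ of $V$ by it has $Q_x=0$ for all $x$. Theorem \ref{existence}, applied to $Q\otimes_{\ZZ[1/p]}\Lambda$ with $\rho$ large, shows that $Q=0$. Grouping the summands into $G$-orbits gives the second description.
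\end{proof}

Let $\mathcal{C}_R(x)$ be the category of smooth $R$-representations $\sigma$ of $K_x$ such that $\sigma=\sigma_x$, and such that $\sigma^{U\cap K_x}=0$ for the unipotent radical $U$ of every proper parabolic subgroup. It is closed under subquotients. The cuspidal types of the introduction are the pairs $(\bar x,\sigma)$ with $\sigma$ a simple object of $\mathcal{C}_R(x)$.

\begin{thm}\label{main}
The functors $V\mapsto(V_x)$ and $(\sigma(x))\mapsto\bigoplus\ind_{K_x}^G\sigma(x)$ are quasi-inverse equivalences between the category of cuspidal $R$-representations of $G$ and
\[
\prod_{\bar x\in G\backslash X/\fa_G}\mathcal{C}_R(x).
\]
In particular, compact induction is a bijection from the $G$-conjugacy classes of cuspidal types to the isomorphism classes of irreducible cuspidal $R$-representations of $G$.
\end{thm}

\begin{proof}
For a smooth representation $\sigma$ of $K_x$, Mackey's formula gives
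\[
(\ind_{K_x}^G\sigma)_U\simeq\bigoplus_{g\in U\backslash G/K_x}\sigma_{g^{-1}Ug\cap K_x}.
\]
The groups on the right are compact and pro-$p$, so their coinvariants agree with their invariants. Thus $\ind_{K_x}^G\sigma$ is cuspidal if and only if $\sigma$ satisfies the second condition defining $\mathcal{C}_R(x)$.

If $V$ is cuspidal, then by Theorem \ref{decomp} so is its summand $\ind_{K_x}^GV_x$. Hence $V_x$ lies in $\mathcal{C}_R(x)$, and the same theorem recovers $V$ naturally from the $V_x$.

Conversely, let $\sigma$ lie in $\mathcal{C}_R(x)$. Then $V=\ind_{K_x}^G\sigma=\bigoplus_{g\in G/K_x}g\sigma$ is cuspidal, and $g\sigma\subseteq V_{gx}$. Comparing with the direct sum in Theorem \ref{decomp}, we find that $V_x=\sigma$, and that $V_y=0$ if $\bar y\notin G\bar x$. This proves the equivalence. The last assertion follows by taking simple objects.
\end{proof}

\end{document}
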